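\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dg}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\hp}{h^{\mathrm{poly}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Decoupling of multi-component KPZ equations at weak noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a one-dimensional random interface with several components or, equivalently, a system of viscous conservation laws driven by conservative noise. The decoupling hypothesis of nonlinear fluctuating hydrodynamics asserts that if the characteristic velocities are distinct, then each normal mode behaves like a scalar KPZ equation. We prove this in the weak noise limit, starting from a flat interface. For any $C^4$ flux, any dissipative viscosity matrix and any noise matrix, the normal modes converge jointly to independent Cole--Hopf solutions, each in its own moving frame. No symmetry of the couplings and no knowledge of an invariant measure is needed.
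\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
Fix an integer $n\ge1$, real $n\times n$ matrices $D$ and $\sigma$, and a function $F:\R^n\to\R^n$. We study an interface $h=(h_1,\dots,h_n)$ that evolves according to
\begin{equation}\label{eq:model}
\partial_t h=D\partial_x^2h+F(\partial_xh)+\epsilon\,\sigma\xi_1,\qquad h(0,\cdot)\equiv0.
\end{equation}
Here $\epsilon$ is a small parameter, and $\xi_1$ is $\R^n$-valued space-time white noise with the spatial Fourier modes $|k|>1$ removed. Space is a circle whose length $M$ satisfies $\epsilon^{-5}\le M\le\epsilon^{-a}$ for some fixed $a\ge 5$. The slope $\partial_xh$ solves a system of $n$ viscous conservation laws with conservative noise. We make three assumptions.
\begin{itemize}
\item \emph{Regularity.} $F$ is $C^4$ near the origin.
\item \emph{Distinct velocities.} The matrix $A:=F'(0)$ is diagonal, with distinct entries $c_1,\dots,c_n$.
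\item \emph{Dissipation.} $D+D^{\mathsf T}$ is positive definite.
\end{itemize}
Thus the system is written in normal modes. A linear change of variables produces this form whenever $F'(0)$ has distinct eigenvalues and there is a positive definite $S$ with $SF'(0)$ symmetric and $SD+D^{\mathsf T}S$ positive definite. This is the usual entropy condition.

One example is the multi-component stochastic Burgers equation of \cite{Spohn}, in which $F$ is a polynomial of degree two. Another is the viscous continuum anharmonic chain, where the slope consists of a stretch $s$ and a velocity $v$, and
\begin{equation}\label{eq:chain}
F(s,v)=(v,V'(s)),\qquad V''(0)=c^2>0,
\end{equation}
with $D$ diagonal and positive. Its normal modes are the sound waves $cs\pm v$.

The limit depends on three constants for each mode:
\[
D_i:=D_{ii},\qquad G_i:=\tfrac12\partial_i^2F_i(0),\qquad B_i:=(\sigma\sigma^{\mathsf T})_{ii}.
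\]
Let $\xi^1,\dots,\xi^n$ be independent space-time white noises on $\R_+\times\R$, and let $H_i$ solve
\begin{equation}\label{eq:kpz}
\partial_tH_i=D_i\partial_x^2H_i+G_i(\partial_xH_i)^2+\sqrt{B_i}\,\xi^i,\qquad H_i(0,\cdot)\equiv0.
\end{equation}
If $G_i\ne0$, we mean the Cole--Hopf solution. That is, $H_i=(D_i/G_i)\log Z_i$, where $Z_i$ is the It\^o solution of $\partial_tZ_i=D_i\partial_x^2Z_i+(G_i/D_i)\sqrt{B_i}Z_i\xi^i$ started from $1$. Write $\bar h(t)$ for the spatial average of $h(t,\cdot)$.

\begin{thm}\label{thm:main}
Fix $T>0$. With probability tending to one as $\epsilon\to0$, the solution of \eqref{eq:model} exists up to time $\epsilon^{-4}T$. There are deterministic velocities $c_i^\epsilon=c_i+O(\epsilon^2\log(1/\epsilon))$ such that the fields
\[
h_i\bigl(\epsilon^{-4}t,\ \epsilon^{-2}x-c_i^\epsilon\epsilon^{-4}t\bigr)-\bar h_i(\epsilon^{-4}t),\qquad i=1,\dots,n,
\]
converge jointly in law to the independent fields $H_i(t,x)-\E H_i(t,0)$. The topology is that of uniform convergence on compact subsets of $[0,T]\times\R$. The same holds with $\bar h$ replaced by a suitable deterministic function of time.
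\end{thm}

\begin{remark}
All other second derivatives of $F$, and the off-diagonal entries of $D$ and $\sigma\sigma^{\mathsf T}$, affect only the centering and the velocities. None of them is assumed to be small. For \eqref{eq:chain}, the two sound waves converge to independent KPZ equations with $G_\pm=\pm V'''(0)/8c^2$, although the cross couplings are as large as $G_\pm$.
\end{remark}

\begin{remark}
The proof couples $h$ to $n$ scalar KPZ equations, with an error that is a positive power of $\epsilon$ uniformly over the circle (Theorem \ref{thm:conc}). The circle is much longer than the distance $\epsilon^{-4}T$ that a wave travels. We use it because, for general $F$, equation \eqref{eq:model} is not known to be well posed on the line.
\end{remark}

\begin{remark}
The theorem concerns the time scale $\epsilon^{-4}$, on which the nonlinearity first matters. It does not settle the decoupling hypothesis for fixed $\epsilon$ and $t\to\infty$. Nor does it address the L\'evy behavior predicted at later times for modes with $G_i=0$ \cite{Spohn,PSSS}.
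\end{remark}

\subsection{Background}
Nonlinear fluctuating hydrodynamics, developed by van Beijeren \cite{vB} and Spohn \cite{Spohn}, describes one-dimensional systems with several conserved quantities by equations of the form \eqref{eq:model}. Its central assumption is the decoupling hypothesis. Since modes with different velocities separate linearly in time, a mode with $G_i\neq0$ should feel only its own nonlinearity. This is the basis for predicting KPZ scaling of sound peaks in anharmonic chains and multi-species lattice gases. Numerical evidence is given in \cite{FSS}.

Rigorous results fall into the following groups.
\begin{itemize}
\item For one component, weak universality is proved in \cite{BG,AKQ,GJ,HQ,HX,AC}, among many other papers. See \cite{LLWZ,Yang} for recent extensions.
\item For several components with \emph{equal} velocities, the limit is a coupled KPZ system \cite{KM,FH,BFS}. So the assumption of distinct velocities cannot be dropped.
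\item With \emph{distinct} velocities, scalar stochastic Burgers equations have been derived for particular models. These include interacting oscillators \cite{ABGS,GH}, the ABC model \cite{CGMO}, and weakly anharmonic chains with conservative noise \cite{HO}.
\item Without noise, small solutions split into scalar Burgers waves \cite{CL}. For periodic data, resonant interactions between three different modes can survive \cite{MR}.
\end{itemize}
The third group is closest to Theorem \ref{thm:main}. Those papers treat stationary dynamics with an explicit product invariant measure, and use martingale methods in the tradition of \cite{GJ}. For general $(F,D,\sigma)$ no invariant measure of \eqref{eq:model} is known. To our knowledge, Theorem \ref{thm:main} is the first proof of decoupling that needs none, and the first for arbitrary couplings.

Our strategy comes from Adhikari and Chatterjee \cite{AC}. They compare a scalar growth rule with the directed polymer that matches it to second order. A renormalization term absorbs the mismatch, and the remaining error cannot grow because each step averages it. We keep this structure, with one polymer for each mode.

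Two things must change. A system has no maximum principle, so we arrange that only the polymers' maximum principle is used. Also, the mismatch in \cite{AC} is of fourth order and has an explicit corrector, whereas here it is of second order. We therefore define the renormalization term implicitly, and estimate it by the Gaussian Poincar\'e inequality.

Several tools are borrowed. The implicit definition is a nudging construction, as in \cite{AOT}. Using the Poincar\'e inequality to bound renormalized quantities without computing the counterterms is an idea of \cite{LOTT}. High frequencies are eliminated by a Schur complement, with a product estimate of the kind used in \cite{GIP}.

\subsection{Outline of the paper}
Section \ref{sec:conv} fixes conventions and Section \ref{sec:poly} introduces the polymers. We will write
\[
h=\hp+Y+(g-\hp),\qquad Y=h-g,
\]
where $g$ solves the decoupled equations with an extra force proportional to $Y$. If $Y$ is nearly constant in space, then so is $g-\hp$, by the maximum principle.

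To control $Y$ we differentiate it with respect to the noise, which leads to linear equations with rough drift. These are estimated in Section \ref{sec:lin}. Section \ref{sec:high} shows that the high frequencies of the drift only change the velocities. Section \ref{sec:Y} defines $Y$. In Section \ref{sec:main} we show that the low-frequency cross couplings average out, and deduce that $Y$ has a small derivative. Section \ref{sec:conc} converts this into concentration, and Section \ref{sec:end} completes the proof.

\section{Conventions}\label{sec:conv}
Put $\lambda=\epsilon^{-2}$ and $\ell=M/\lambda\ge\lambda^{3/2}$, and let $\T$ be the circle of length $\ell$. We may assume that $F(0)=0$. Write $\partial$ for $\partial_x$, and let $\Pi_R$ be the projection onto spatial frequencies $|k|\le R$. Put $\Pi_R^\perp=1-\Pi_R$. For a set $I$ of frequencies, $\Pi_I$ is the projection onto $I$.

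From now on $h$ denotes the rescaled field $h(\lambda^2t,\lambda x)$, and $u=\partial h$. On $[0,T]\times\T$,
\begin{equation}\label{eq:h}
\partial_th=\cL h+\lambda^2\Phi(u/\lambda)+\eta,\qquad \cL=\lambda A\partial+D\partial^2,\qquad \eta=\sigma\Pi_\lambda\xi,
\end{equation}
where $\xi$ is white noise and $\Phi(y)=F(y)-Ay$. We modify $\Phi$ away from the origin so that it is $C^4$ with compact support. Then \eqref{eq:h} has a global solution, which is differentiable in the noise. We will prove that $u/\lambda$ stays small, so that the modification is never seen. Let $\beta(y)$ be the matrix $\Phi''(0)[y,\cdot\,]$.

A superscript $\dg$ refers to the decoupled system. Thus $\cL^\dg=\lambda A\partial+\operatorname{diag}(D_i)\partial^2$ and $\beta^\dg(y)=\operatorname{diag}(2G_iy_i)$. The function $\Phi^\dg$ is smooth, has compact support, and equals $(G_iy_i^2)_i$ near the origin. The Fourier symbols satisfy
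\begin{equation}\label{eq:symbol}
|e^{s\cL(k)}|\le e^{-ck^2s},\qquad |e^{s\cL(k)}-e^{s\cL^\dg(k)}|\le C\lambda^{-1}|k|\,e^{-ck^2s}.
\end{equation}
The first bound holds because $A$ is symmetric. It implies the second when $|k|\ge c\lambda$. For smaller $k$, use that $A+\ii\kappa D$ has eigenvalues $c_j+\ii\kappa D_j+O(\kappa^2)$ and an eigenvector matrix $I+O(\kappa)$, with $\kappa=k/\lambda$. Define
\[
P_\mu f(t)=\int_0^te^{(t-s)(\cL-\mu)}f(s)\,ds,\qquad X=\partial P_0\eta,
\]
and define $P^\dg_\mu$ and $X^\dg$ in the same way from $\cL^\dg$.

\subsection*{Scales}
Let $N$ be a large absolute constant, and set
\[
r=\lambda^{1/N^4},\qquad m=\lambda^{1/N^3},\qquad\theta=\lambda^{-1/N^2},\qquad K\asymp\lambda^{1/N},
\]
with $K$ a power of $4$. Put $K'=\sqrt K$, $\Pi=\Pi_K$ and $\Pi'=\Pi_{K'}$. We write $x\lesssim y$ if $x\le C(\log\lambda)^Cy$. Multiplicative constants may depend on $F,D,\sigma,T,a$. The exponents in expressions such as $r^C$, $m^C$, $K^C$ and $K^{-c}$ are absolute, and in particular do not depend on $N$. Hence, for $N$ large, each of
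\[
\log\lambda,\quad r,\quad m,\quad 1/\theta,\quad K,\quad\lambda
\]
is negligible against the next, whatever such powers are taken. We always assume that $\lambda$ is large.

\subsection*{Norms}
Let $\|f\|$ be the norm of $L^2(\T)$. Let $\|f\|_+$ be the $L^2$ norm after applying the Fourier multiplier $\min(1+|k|,\lambda)^{1/2}$. For a function on $[0,t]\times\T$, let $\|w\|_p$ and $\|w\|_{p,+}$ be the $L^p$ norms in time of these two quantities. Let $\|w\|_{\sup}$ be the supremum in space and time, and put
\[
\tn w=\|w\|_\infty+\|w\|_{4,+}.
\]
Let $\bar q$ be the power of $2$ in $[4\lambda,8\lambda)$. Set $\Delta_1=\Pi_1$, $\Delta_q=\Pi_q-\Pi_{q/2}$ for dyadic $1<q<\bar q$, and $\Delta_{\bar q}=\Pi_{\bar q/2}^\perp$. Define
\[
[b]=\max_q q^{-1/2}\|\Delta_qb\|_{\sup}.
\]
By the usual bound on the Dirichlet kernel, these projections have norm $\lesssim1$ on $L^\infty(\T)$. For an interval $I$ with $|I|\ge1/\ell$, we have Bernstein's inequality $\sup|\Pi_If|\le C|I|^{1/2}\|f\|$.

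\subsection*{Probability}
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\lambda^{-p})$ for every $p$. We often pass from a bound that holds w.o.p.\ at each point to a uniform bound, using a net with polynomially many points. This is allowed because the fields concerned have H\"older norms whose moments are polynomial in $\lambda$. For $X$ and $X^\dg$ this is clear, as they consist of polynomially many Ornstein--Uhlenbeck processes. For solutions of equations like \eqref{eq:h} it follows from Duhamel's formula, since the nonlinearity is bounded and $\partial e^{s\cL}$ maps $L^2$ to $C^{1/4}$ with norm $O(s^{-7/8})$.

We write $\nabla$ for the gradient with respect to $\xi$ in the Cameron--Martin space $L^2([0,T]\times\T)^n$. We use two known inequalities. The first is the Gaussian Poincar\'e inequality in $L^p$ \cite{Pisier}:
\begin{equation}\label{eq:poincare}
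\E|f-\E f|^p\le C_p\,\E|\nabla f|^p,\qquad p\ge2.
\end{equation}
The second concerns independent centered random $d\times d$ matrices $T_j$. In operator norm,
\begin{equation}\label{eq:matrix}
\Bigl(\E\Bigl|\sum_jT_j\Bigr|^p\Bigr)^{1/p}\le C_p\,d^{1/p}\Bigl(\sum_j(\E|T_j|^p)^{2/p}\Bigr)^{1/2},\qquad p\ge2.
\end{equation}
This follows by symmetrization from the fact that the Schatten $p$-class has type $2$ \cite{TJ}.

\section{The directed polymer model}\label{sec:poly}
Let $\gamma=\operatorname{diag}(\gamma_i)$ be a deterministic matrix with $|\gamma|\le C\log\lambda$. It will be chosen in Section \ref{sec:high}. Put $v_i=\lambda c_i+\gamma_i$, and let
\begin{equation}\label{eq:poly}
\partial_t\hp_i=v_i\partial\hp_i+D_i\partial^2\hp_i+G_i(\partial\hp_i)^2+\eta_i,\qquad \hp(0)=0.
\end{equation}
Suppose that $G_i\neq0$, and put $\kappa=G_i/D_i$. Up to a deterministic multiple of $t$, we have $\hp_i=\kappa^{-1}\log Z$, where
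\begin{equation}\label{eq:Z}
\partial_tZ=v_i\partial Z+D_i\partial^2Z+\kappa Z\eta_i,\qquad Z(0)=1,
\end{equation}
in the It\^o sense. Thus $Z$ is the partition function of a directed polymer in the environment $\eta_i$.

For a field $g$, let $Q^g_{t,s}$ be the propagator of the diagonal system
\[
\partial_t\psi=\cL^\dg\psi+(\gamma+\beta^\dg(\partial g))\partial\psi .
\]
In each component it is a Markov operator. We write $Q_{t,s}$ when $g=\hp$. The following deterministic lemma plays the role of the error propagation step of \cite{AC}.

\begin{lmm}\label{lem:max}
Let $g$ solve \eqref{eq:poly} with an additional continuous force $V$, and put $V_*=\int_0^t\sup_x|V(s,x)|\,ds$. Then on $[0,t]$ we have $|g_i-\hp_i|\le V_*$ for each $i$. Moreover, $Q^g\le e^{CV_*}Q$ as positive operators.
\end{lmm}

\begin{proof}
Fix $i$ and drop it from the notation. The difference $\varphi=g-\hp$ solves
\[
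\partial_t\varphi=D\partial^2\varphi+(v+G\partial g+G\partial\hp)\partial\varphi+V,
\]
so the first claim is the maximum principle. If $G=0$, then $Q^g=Q$. Otherwise, let $\psi$ evolve by $Q^g$. A direct computation shows that $\tilde\psi=e^{\kappa\varphi}\psi$ solves
\[
\partial_t\tilde\psi=D\partial^2\tilde\psi+(v+2G\partial\hp)\partial\tilde\psi+\kappa V\tilde\psi.
\]
The second claim now follows from the maximum principle and the first claim.
\end{proof}

\begin{lmm}\label{lem:poly}
W.o.p., for all $0\le s\le t\le T$ and $x,y\in\T$,
\[
|\hp(t,x)-\hp(t,y)|\le r|x-y|^{1/2}+\lambda^{-1},\qquad\|Q_{t,s}\|_{L^2\to L^2}\le r.
\]
\end{lmm}

\begin{proof}
If $G_i=0$, then $\hp_i$ is Gaussian and $Q$ is a heat semigroup, and the claims are standard. Suppose that $G_i\ne0$, and work in the frame that removes the term $v_i\partial Z$. Since $\Pi_\lambda$ is a contraction on $L^2$, the usual moment estimates for white noise \cite{Walsh,BC} apply to \eqref{eq:Z}, uniformly in $\lambda$. They give $\E|\nabla Z(t,x)|^2\le C$ and
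\begin{equation}\label{eq:Zmom}
\E Z(t,x)^p\le C_p,\qquad \E|Z(t,x)-Z(t',x')|^p\le C_p(|x-x'|^{1/2}+|t-t'|^{1/4})^p.
\end{equation}
Differentiating \eqref{eq:Z} in $x$ shows that the spatial derivatives of $Z$ have moments that are polynomial in $\lambda$.

For negative moments we use the convexity argument of \cite{MF}, which also underlies the lower bound in \cite{AC}. Since $\E Z=1$, the Paley--Zygmund and Markov inequalities show that $\mathcal A=\{Z\ge1/2,\ |\nabla\log Z|\le C\}$ has probability at least $c$, if $C$ is large. By the Feynman--Kac formula, $\log Z$ is convex in $\xi$. Hence $\log Z\ge-\log2-C\operatorname{dist}(\xi,\mathcal A)$, where the distance is the Cameron--Martin distance. Gaussian isoperimetry gives
\begin{equation}\label{eq:Zneg}
\E Z(t,x)^{-p}\le C_p.
\end{equation}
A net argument now gives $r^{-1/4}\le Z\le r^{1/4}$ w.o.p., and then the first claim.

Let $\cZ_{t,s}$ be the propagator of \eqref{eq:Z}. Then $Q_{t,s}\psi=Z(t)^{-1}\cZ_{t,s}(Z(s)\psi)$. By time reversal, $\cZ_{t,s}^*1$ has the law of $Z(t-s)$, up to reflection. So w.o.p., for $s,t$ in a net of polynomial size, $Q_{t,s}^*1\le r^{3/4}$. Since $Q_{t,s}1=1$, Schur's test bounds the norm by $r^{3/8}$. Finally, $\partial\hp$ is polynomially bounded w.o.p. By the energy estimate, $Q$ then has norm at most $2$ over any interval shorter than the mesh, if the net is fine enough.
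\end{proof}

\section{Bounds for linear equations with rough drift}\label{sec:lin}
This section is deterministic, and applies equally to $P_\mu$ and $P^\dg_\mu$. For a matrix field $b$, write $S^b_\mu w=\partial P_\mu(bw)$.

\begin{lmm}\label{lem:lin}
Let $\mu\ge0$, $1\le R\le\lambda$ and $S=S^b_\mu$. Then
\begin{align}
|\langle\phi,bw\rangle|&\lesssim[b]\,(\|\phi\|_+\|w\|+\|\phi\|\|w\|_+)\quad\text{at each time},\label{eq:form}\\
\|Sw\|_\infty&\lesssim(1+\mu)^{-1/4}[b]\tn w,\label{eq:S1}\\
\|Sw\|_{4,+}&\lesssim[b]\,(\|w\|_4+(1+\mu)^{-1/4}\|w\|_{4,+}),\label{eq:S2}\\
\|Sw\|_{\infty,+}+\|Sw\|_{\sup}+\|P_\mu(bw)\|_\infty&\lesssim[b]\tn w,\label{eq:S3}\\
\tn{\Pi_R^\perp S\Pi_R^\perp w}&\lesssim R^{-1/2}[b]\tn w,\label{eq:S4}\\
\tn{\partial P_\mu f}\lesssim\|f\|_2,\qquad\tn{S\Pi_R^\perp\partial P_\mu f}&\lesssim R^{-1/6}[b]\|f\|_2.\label{eq:S5}
\end{align}
\end{lmm}

\begin{proof}
For $q>1$ we have $\langle\Pi_{q/4}\phi,(\Delta_qb)\Pi_{q/4}w\rangle=0$ and $\|\Pi_{q/4}^\perp w\|\le Cq^{-1/2}\|w\|_+$. Summing over the $O(\log\lambda)$ values of $q$ gives \eqref{eq:form}. Put
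\[
a_0(s)=s^{-1/2},\quad a_1(s)=\min(s^{-3/4},\lambda^{1/2}s^{-1/2}),\quad a_2(s)=\min(s^{-1},\lambda s^{-1/2}).
\]
By duality, \eqref{eq:symbol} and \eqref{eq:form},
\begin{align*}
\|Sw(t)\|&\lesssim[b]\int_0^te^{-\mu s}\bigl(a_1(s)\|w(t-s)\|+a_0(s)\|w(t-s)\|_+\bigr)\,ds,\\
\|Sw(t)\|_+&\lesssim[b]\int_0^te^{-\mu s}\bigl(a_2(s)\|w(t-s)\|+a_1(s)\|w(t-s)\|_+\bigr)\,ds.
\end{align*}
On $[0,T]$, the $L^1$ norm of $e^{-\mu s}a_1$ and the $L^{4/3}$ norm of $e^{-\mu s}a_0$ are $O((1+\mu)^{-1/4})$. The $L^1$ norm of $a_2$ and the $L^{4/3}$ norm of $a_1$ are $\lesssim1$. Young's inequality gives \eqref{eq:S1}, \eqref{eq:S2} and the first bound in \eqref{eq:S3}. The third bound in \eqref{eq:S3} is obtained in the same way, with kernels $s^{-1/4}$ and $1$.

For the second bound in \eqref{eq:S3}, note that $\sup|\Pi_\lambda f|\lesssim\|f\|_+$. On the remaining frequencies, use $\|b\|_{\sup}\lesssim\lambda^{1/2}[b]$, together with the fact that $\Pi_\lambda^\perp\partial e^{s\cL}$ maps $L^2$ to $L^\infty$ with norm $O(s^{-3/4}e^{-c\lambda^2s})$.

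If the output is projected by $\Pi_R^\perp$, we may replace $\mu$ by $\mu+cR^2$ in the kernels. Since $\|\Pi_R^\perp w\|_4\le CR^{-1/2}\|w\|_{4,+}$, this proves \eqref{eq:S4}.

Estimating each Fourier mode separately, $\partial P_\mu f$ is bounded by $C\|f\|_2$ in $L^\infty_tL^2_x$ and in $L^2_tH^1_x$. Interpolation gives the first bound in \eqref{eq:S5}. It also shows that $w=\Pi_R^\perp\partial P_\mu f$ satisfies $\|w\|_6+\|w\|_{3,+}\lesssim R^{-1/6}\|f\|_2$. Since $a_1\in L^{6/5}$ and $a_0\in L^{3/2}$ uniformly in $\lambda$, Young's inequality gives $\tn{Sw}\lesssim[b](\|w\|_6+\|w\|_{3,+})$. This proves the second bound.
\end{proof}

\begin{cor}\label{cor:inv}
Let $m_0=r^{40}$. If $[b]\le r^3$ and $\mu\ge m_0$, then $1-S^b_\mu$ and $1-\Pi S^b_\mu$ have inverses of norm at most $r^5$ for $\tn\cdot$.
\end{cor}

\begin{proof}
By \eqref{eq:S1} and \eqref{eq:S2}, both $S^b_\mu$ and $\Pi S^b_\mu$ have norm at most $1/2$ for the norm $\|w\|_\infty+(4r^4)^{-1}\|w\|_{4,+}$.
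\end{proof}

\section{The contribution of high frequencies}\label{sec:high}
Define
\[
\cT z=\Pi'\Bigl(\beta(X)\,\Pi^\perp\partial P_m\bigl(\beta(X)\Pi'z\bigr)\Bigr),\qquad b_2=\frac1{2\lambda}\Phi'''(0)[X,X,\cdot\,].
\]
Define $\cT^\dg$ in the same way from $\beta^\dg$, $X^\dg$ and $P^\dg_m$. The operator $\cT$ describes a slow wave that is scattered to high frequency and back. We show that it acts as a constant matrix.

\begin{lmm}\label{lem:high}
There are deterministic real matrices $\Gamma_1,\Gamma_2$, of norm at most $C\log\lambda$, such that the following hold w.o.p.
\begin{enumerate}
\item $[X]+[X^\dg]\le r$ and $\|\Pi_{2K}(X-X^\dg)\|_{\sup}\le1$.
\item Let $t\le T$, and let $z=\Pi z$ be any function on $[0,t]\times\T$ with $z(0)=0$, $\|z\|_\infty\le1$ and $\|\partial_tz\|_2\le\lambda^{5/4}$. Then
\[
\|\cT z-\Gamma_1\Pi'z\|_2+\|\cT^\dg z\|_2+\|\Pi(b_2z)-\Gamma_2z\|_2\le K^{-1/5}.
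\]
\end{enumerate}
\end{lmm}

\begin{proof}
Write $X=\ell^{-1/2}\sum_{0<|p|\le\lambda}X_pe^{\ii px}$. The processes $X_p$ are independent for different $|p|$. For $s\le t$,
\[
\E X_p(t)X_p(t-s)^*=e^{s\cL(p)}C_p(t-s),\qquad C_p(t)=p^2\int_0^te^{s\cL(p)}\sigma\sigma^{\mathsf T}e^{s\cL(p)^*}ds.
\]
By \eqref{eq:symbol}, $|C_p(t)|\le C$ and $|C_p(t)-C_p(\infty)|\le Ce^{-cp^2t}$. So $\Delta_qX$ has variance $O(q)$, and the same holds for $X^\dg$. Also by \eqref{eq:symbol}, $\Pi_{2K}(X-X^\dg)$ has variance $O(K^3/\lambda^2)$. This proves (1).

Let $\Gamma_2=\lim_{t\to\infty}\E b_2(t)$, which is bounded. Then $|\E b_2(t)-\Gamma_2|\le C\lambda^{-1}\min(\lambda,t^{-1/2})$. The field $\Pi_{2K}(b_2-\E b_2)$ lies in the second Wiener chaos and has variance $O(K/\lambda)$. By hypercontractivity it is at most $\lambda^{-1/4}$ w.o.p. Only $\Pi_{2K}b_2$ contributes to $\Pi(b_2z)$, so the bound on this term follows.

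It remains to treat $\cT$. We have $\cT z(t)=\int_0^te^{-ms}\cT_{t,s}z(t-s)\,ds$, where
\[
\cT_{t,s}=\Pi'\beta(X(t))\,\Pi^\perp\partial e^{s\cL}\beta(X(t-s))\,\Pi'.
\]

\emph{Step 1: Fluctuations.} Split $\Pi^\perp$ into the projections onto the bands $jK'<|k|\le(j+1)K'$. The $j$th term involves only the modes $X_p$ with $(j-1)K'<|p|\le(j+2)K'$. So the terms with $j$ in a given class modulo $3$ are independent.

The part of $X$ formed by these modes has variance $O(K')$, and its supremum has $L^p$ norm $\lesssim\sqrt{K'}$. Hence the operator norm of the $j$th term has $L^p$ norm $\lesssim qK'e^{-cq^2s}$, where $q=jK'$. The range of $\Pi'$ has polynomial dimension. By \eqref{eq:matrix} and a net argument, w.o.p., for all $s$ and $t$,
\[
\|\cT_{t,s}-\E\cT_{t,s}\|_{L^2\to L^2}\le\lambda^{-1}+r\sum_{q\ge K\text{ dyadic}}(q/K')^{1/2}\,qK'e^{-cq^2s}.
\]
The integral of the right side in $s$ is $O(rK^{-1/4})$.

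\emph{Step 2: The mean.} The operator $\E\cT_{t,s}$ is the Fourier multiplier on $|k|\le K'$ given by
\begin{equation}\label{eq:mean}
\frac1\ell\sum_{p:\,|p+k|>K}\E\Bigl[\beta(X_{-p}(t))\,\ii(p+k)e^{s\cL(p+k)}\beta(X_p(t-s))\Bigr].
\end{equation}
Each summand is $O(|p|e^{-cp^2s})$. We measure errors by the integral in $s$ of their supremum over $t$ and $k$. This bounds their norm as operators for $\|\cdot\|_2$. Replacing the constraint by $|p|>K$ costs $O(K'/K)$. Put $p_1=\lambda^{3/4}$.

Consider first the range $K<|p|\le p_1$. By \eqref{eq:symbol}, we may replace $\cL$ by $\cL^\dg$ everywhere, at a cost $O(p_1/\lambda)$. The off-diagonal entries of $C_p$ are then $O(|p|/\lambda)$, because the velocities are distinct. They can be dropped at the same cost. Replacing $(p+k)e^{-D_l(p+k)^2s}$ by $pe^{-D_lp^2s}$ costs $O(K'/K)$. What remains is a linear combination, with bounded coefficients, of the sums
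\[
\frac1\ell\sum_{K<|p|\le p_1}p\,e^{\ii\lambda(c_l-c_j)ps}\,e^{-(D_j+D_l)p^2s}\bigl(1-e^{-2D_jp^2(t-s)}\bigr).
\]
If $j=l$, the summand is odd in $p$ and the sum vanishes. If $j\ne l$, sum by parts on each dyadic range $|p|\asymp q$. Since $\lambda s=o(\ell)$, that range contributes $O(q\min(q,(\lambda s)^{-1})e^{-cq^2s})$, whose integral in $s$ is $\lesssim q/\lambda$. Altogether, the frequencies $|p|\le p_1$ contribute $\lesssim K'/K+\lambda^{-1/4}$.

Consider next the range $p_1<|p|\le\lambda$. Since $|\cL(p+k)-\cL(p)|\le C\lambda K'$, we may set $k=0$ and drop $e^{-ms}$, at a cost $\lesssim K\lambda/p_1^2=K\lambda^{-1/2}$. Replacing $z(t-s)$ by $z(t)$ produces an error $\lesssim p_1^{-2}\|\partial_tz\|_2\le\lambda^{-1/4}$ in the norm $\|\cdot\|_2$.

Finally, replace $C_p(t-s)$ by $C_p(\infty)$ and extend the integral to $s\in(0,\infty)$. The error at time $t$ is $\lesssim e^{-cp_1^2t}\|z(t)\|\le e^{-cp_1^2t}t^{1/2}\|\partial_tz\|_2$. Its $L^2$ norm in time is again $\lesssim\lambda^{-1/4}$.

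We are left with $\Gamma_1\Pi'z(t)$ for a constant matrix $\Gamma_1$. This matrix is real by the symmetry $p\mapsto-p$, and $|\Gamma_1|\le C\ell^{-1}\sum_{p_1<|p|\le\lambda}|p|^{-1}\le C\log\lambda$.

The same argument applies to $\cT^\dg$. There the summand of \eqref{eq:mean} at $k=0$ is odd in $p$, so the limiting matrix is zero.
\end{proof}

We now fix $\Gamma=\Gamma_1+\Gamma_2$, and let $\gamma$ be the diagonal part of $\Gamma$. The velocities in Theorem \ref{thm:main} are $c_i^\epsilon=c_i+\gamma_i/\lambda$.

\section{The renormalization term}\label{sec:Y}
Let $g$ solve
\begin{equation}\label{eq:g}
\partial_tg=\cL^\dg g+\gamma\partial g+\lambda^2\Phi^\dg(\partial g/\lambda)+\eta+m(h-g),\qquad g(0)=0,
\end{equation}
and put $Y=h-g$. Thus $g$ follows the decoupled dynamics, but is pulled towards $h$ at rate $m$.

Put $U=\Pi_{2K}u$, $\tau=\lambda^{-1/2}$ and $\rho=\lambda^{-1/4}$. Partition the frequency axis into intervals $I$ of length $\rho$. The \emph{observables up to time $t$} are the real and imaginary parts of the components of the following quantities, for $x\in\T$ and $s\le t$:
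\begin{itemize}
\item[(O1)] $m^{-1/4}(u-X)(s,x)$ and $m^{-1/4}(\partial g-X^\dg)(s,x)$;
\item[(O2)] $\theta^{-1}q^{-1/2}\Delta_q\partial Y(s,x)$, for dyadic $q\le2K$;
\item[(O3)] $\theta^{-1/3}(Y(s,x)-\bar Y(s))$;
\item[(O4)] $\lambda^{1/16}\,\Pi_IU(s,x)$, for each $I$;
\item[(O5)] $\lambda^{1/8}\bigl(U_j(s',x)-U_j(s,x+\lambda c_j(s'-s))\bigr)$, for $s\le s'\le\min(t,s+2\tau)$.
\end{itemize}
Each observable, as a function of $x$, has spatial average zero. Let $\cN_t$ be the supremum of their absolute values. It is continuous and nondecreasing in $t$, and $\cN_0=0$.

Let $\Omega_0$ be the event on which the conclusions of Lemmas \ref{lem:poly} and \ref{lem:high} hold. It is invariant under spatial translations. Let $\Omega_1$ be the event on which they hold with their upper bounds doubled. There is a constant $C_1$ such that
\begin{equation}\label{eq:nbhd}
\operatorname{dist}(\xi,\Omega_0)<\lambda^{-C_1}\quad\Longrightarrow\quad\xi\in\Omega_1 .
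\end{equation}
Indeed, adding $v$ to $\xi$ adds to \eqref{eq:poly} a force with $V_*\le C\lambda^{1/2}\|v\|_2$, so Lemma \ref{lem:max} handles the bounds of Lemma \ref{lem:poly}. It changes $X$ and $X^\dg$ by at most $\lambda^C\|v\|_2$ in supremum norm, which handles those of Lemma \ref{lem:high}.

Call the noise \emph{good up to time $t$} if $\xi\in\Omega_1$ and $\cN_t\le1$. We will use three drifts:
\[
b=\lambda\Phi'(u/\lambda),\qquad b^g=\gamma+\beta^\dg(\partial g),\qquad b^*=\gamma+\beta^\dg(\Pi_{2K}u+\Pi_{2K}^\perp\partial g).
\]

\begin{lmm}\label{lem:good}
Suppose that the noise is good up to time $t$. Then the following hold on $[0,t]$.
\begin{enumerate}
\item $\|u\|_{\sup}+\|\partial g\|_{\sup}\lesssim r\lambda^{1/2}$.
\item The spatial oscillation of $h-\hp$ is at most $Cm\theta^{1/3}$, and the operators $Q^g$ have norm at most $Cr$ on $L^2$.
\item $[b]$, $[b^g]$, $[b^*]$ and $[\gamma+\beta^\dg(u)]$ are at most $r^3$, and $[b^*-b^g]\le C\theta$.
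\item $\|b-\beta(u)-b_2\|_{\sup}\le\lambda^{-1/4}$, and $\|b-\beta(X)\|_{\sup}+\|b^*-\beta^\dg(X^\dg)\|_{\sup}\le m$.
\end{enumerate}
\end{lmm}

\begin{proof}
Part (1) follows from (O1) and Lemma \ref{lem:high}. In particular, the modifications of $\Phi$ and $\Phi^\dg$ are not seen. Therefore $g-m\int_0^t\bar Y$ solves \eqref{eq:poly} with the additional force $m(Y-\bar Y)$, which is $O(m\theta^{1/3})$ by (O3). Lemmas \ref{lem:max} and \ref{lem:poly} give (2).

For $q\le m$, the H\"older bound of Lemma \ref{lem:poly} gives $\|\Delta_q\partial\hp\|_{\sup}\lesssim rq^{1/2}$. (Apply a smooth frequency cutoff before the sharp one.) Since $m^2\theta^{1/3}\le1$, the same bound holds for $u$ and $\partial g$. For $q>m$ it follows from (O1) and the bounds on $X$ and $X^\dg$. Hence $[u]+[\partial g]\lesssim r$. By Taylor's theorem,
\[
b=\beta(u)+\tfrac1{2\lambda}\Phi'''(0)[u,u,\cdot\,]+O(|u|^3/\lambda^2).
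\]
Together with (1), (O1), (O2) and Lemma \ref{lem:high}(1), this gives (3) and (4).
\end{proof}

\section{The main argument}\label{sec:main}
Throughout this section the noise is fixed and good up to time $t$, and all norms refer to $[0,t]$. The arguments are deterministic. We first show that the cross couplings average out at low frequencies.

\begin{lmm}\label{lem:avg}
Let $\zeta=\Pi\zeta$ satisfy $\|\zeta\|_\infty+\|(\partial_t-\lambda A\partial)\zeta\|_2\le1$, and put $z=\partial\zeta$. Then
\[
\tn{\Pi\partial P^\dg_m\bigl((\beta(u)-\beta^\dg(u)+\Gamma-\gamma)z\bigr)}\le K^C\lambda^{-1/16}.
\]
\end{lmm}

\begin{proof}
On the range of $\Pi$ we have $\tn\cdot\le CK^{1/2}\|\cdot\|_\infty$. So it suffices to test component $i$, at a time $t'\le t$, against a unit vector in $L^2$. This gives a sum of terms of two types:
\[
\int_0^{t'}\!\!\int_\T\phi\,U_jz_l\quad(i,j,l\text{ not all equal}),\qquad\quad\Gamma_{il}\int_0^{t'}\!\!\int_\T\phi\,z_l\quad(l\ne i).
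\]
Here $\phi=\partial\psi$, where $\psi=\Pi\psi$ solves the adjoint equation for mode $i$. Thus $\|\psi\|_\infty+\|(\partial_t-\lambda c_i\partial)\psi\|_2\le K^C$. Note also that $\|U\|_{\sup}\le K$.

Consider the first type. Insert a partition of unity $\sum_\alpha\chi((s-s_\alpha)/\tau)$, with $s_\alpha=\alpha\tau$ and $\chi$ smooth and supported in $(0,2)$. The pieces that meet $0$ or $t'$ contribute at most $K^C\tau$.

In every other piece, replace $\phi(s,x)$ by $\phi(s_\alpha,x+\lambda c_i(s-s_\alpha))$. Do the same for $U_j$ and $z_l$, with velocities $c_j$ and $c_l$. This changes $\phi$ and $z_l$ by at most $K^C\tau^{1/2}$ in $L^2(\T)$. By (O5), it changes $U_j$ by at most $\lambda^{-1/8}$ uniformly. The total error is at most $K^C\lambda^{-1/8}$.

Now expand one piece in Fourier series, with frequency $p$ for $U_j$ and frequency $k$ for $z_l$. The time integral has modulus $\tau|\widehat\chi(\lambda^{1/2}\Omega)|$, where
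\[
\Omega=(c_j-c_i)p+(c_l-c_i)k .
\]
There are polynomially many modes, and $\widehat\chi$ decays rapidly. So any set of pairs $(p,k)$ on which $|\Omega|\ge\rho$ contributes $O(\lambda^{-10})$ and may be discarded. There are three cases.

If $j=l\ne i$, then $|\Omega|<\rho$ forces $|p+k|\le C\rho$. We may therefore replace $\phi$ by $\Pi_{C\rho}\phi$. Since $\phi$ is a derivative, this has norm at most $K^C\rho$.

If $j=i\ne l$, then $|\Omega|<\rho$ forces $|k|\le C\rho$. We replace $z_l$ by $\Pi_{C\rho}z_l$, which is small for the same reason. This argument also handles the terms of the second type, for which $p=0$.

Finally, suppose that $j\notin\{i,l\}$. Decompose $U_j$ and $z_l$ into their projections on the intervals $I$ and $J$ of our partition. Keep only the pairs $(I,J)$ that contain a point with $|\Omega|<\rho$. Each $J$ has a bounded number of partners $I$. On these pairs,
\[
p+k=\frac{c_j-c_l}{c_j-c_i}\,k+O(\rho).
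\]
Since $c_j\ne c_l$, the sets $I+J$ have bounded overlap. By the Cauchy--Schwarz inequality and (O4), the piece is at most
\[
C\tau\max_I\|\Pi_IU_j\|_{\sup}\,\|\phi(s_\alpha)\|\,\|z_l(s_\alpha)\|\le K^C\tau\lambda^{-1/16}.
\]
Summing over the $O(1/\tau)$ pieces completes the proof.
\end{proof}

The next lemma says that the linearized system decouples over times of order $1/m$.

\begin{lmm}\label{lem:compare}
Let $w=\partial P_m(f+bw)$ and $w^*=\partial P^\dg_m(f+b^*w^*)$. Then
\[
\|\Pi_{2K}(w-w^*)\|_\infty\le K^{-c}\|f\|_2.
\]
\end{lmm}

\begin{proof}
Let $\|f\|_2=1$ and $S=S^b_m$. By Corollary \ref{cor:inv}, $\tn w+\tn{w^*}\le r^C$. Write $y\approx y'$ if $\tn{y-y'}\le K^{-c}$. Since $c$ may decrease from line to line, this relation is preserved by operators of norm at most $m^C$.

Put $z=\Pi w$ and $z^\perp=\Pi^\perp(w-\partial P_mf)$. By \eqref{eq:S5},
\[
z+z^\perp\approx\Pi\partial P_mf+S(z+z^\perp).
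\]
Apply $\Pi^\perp$ and use \eqref{eq:S4} with $R=K'$. This gives $z^\perp\approx\Pi^\perp S\Pi'z$. For the same reason, $\Pi Sz^\perp\approx\Pi'Sz^\perp$.

In both expressions, only the frequencies of $b$ above $K/2$ contribute. By Lemma \ref{lem:good}(4), $[\Pi_{K/2}^\perp(b-\beta(X))]\lesssim mK^{-1/2}$. So $b$ may be replaced by $\beta(X)$ in both, and we get $\Pi Sz^\perp\approx\partial P_m\cT z$. Using Lemma \ref{lem:good}(4) again for the term $\Pi Sz$,
\begin{equation}\label{eq:reduced0}
z\approx\Pi\partial P_m\bigl(f+\beta(u)z+b_2z+\cT z\bigr).
\end{equation}

We have exactly $z=\partial\zeta$ with $\zeta=\Pi P_m(f+bw)$. By \eqref{eq:form} and \eqref{eq:S3},
\[
\|\zeta\|_\infty+\|(\partial_t-\lambda A\partial)\zeta\|_2\le K^C.
\]
In particular $\|\partial_tz\|_2\le\lambda K^C$, so Lemma \ref{lem:high}(2) applies to $r^{-C}z$. Also $\|z-\Pi'z\|_2\le r^CK^{-1/4}$. Hence we may replace $b_2z+\cT z$ by $\Gamma z$ in \eqref{eq:reduced0}. By \eqref{eq:symbol}, replacing $P_m$ by $P_m^\dg$ costs $K^C/\lambda$. Lemma \ref{lem:avg} then removes the cross couplings, and we obtain
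\begin{equation}\label{eq:reduced}
z\approx\Pi\partial P^\dg_m\bigl(f+(\gamma+\beta^\dg(u))z\bigr).
\end{equation}

Now repeat the elimination of high frequencies for $z^*=\Pi w^*$, with $P^\dg_m$ and $\beta^\dg(X^\dg)$ in place of $P_m$ and $\beta(X)$. Here $\Pi(b^*z^*)=\Pi((\gamma+\beta^\dg(u))z^*)$ exactly, and $\cT^\dg z^*$ is negligible by Lemma \ref{lem:high}(2). So $z^*$ also satisfies \eqref{eq:reduced}. By Corollary \ref{cor:inv}, $z\approx z^*$.

On the band $K<|k|\le2K$, the terms $\partial P_mf$ and $\partial P_m^\dg f$ differ by at most $K^C/\lambda$. The remaining parts of $w$ and $w^*$ are at most $r^CK^{-1/2}$ in the norm $\|\cdot\|_\infty$, by \eqref{eq:S3}.
\end{proof}

\begin{thm}\label{thm:grad}
If the noise is good up to time $t$, then every observable up to time $t$ has gradient of norm at most $1/r$. Moreover, $|\nabla\bar h(s)|\le r^C\ell^{-1/2}$ for $s\le t$.
\end{thm}

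\begin{proof}
Take a direction $v$ with $\|v\|_2=1$, and put $f_0=\sigma\Pi_\lambda v$. Let $\delta$ and $\delta^g$ be the derivatives of $h$ and $g$ in this direction. Put $w=\partial\delta$, $w^g=\partial\delta^g$ and $e=\delta-\delta^g$. Then
\begin{equation}\label{eq:delta}
\partial_t\delta=\cL\delta+bw+f_0,\qquad\partial_t\delta^g=\cL^\dg\delta^g+b^gw^g+f_0+me.
\end{equation}
Define
\[
W=\tn w+\tn{w^g},\qquad\mathcal E=\|\Pi_{2K}\partial e\|_\infty.
\]
Both are finite, since the drifts are bounded.

\emph{Step 1: Short times.} With $f=f_0+m\delta$, equations \eqref{eq:delta} read
\[
\delta=P_m(f+bw),\qquad\delta^g=P^\dg_m(f+b^gw^g).
\]
The two have the same source. This is the purpose of the last term in \eqref{eq:g}. Since $\delta=P_0(f_0+bw)$, the bound \eqref{eq:S3} gives $\|\delta\|_\infty\le r^C(1+W)$. Consequently $\|f\|_2+\|e\|_\infty\le mr^C(1+W)$.

Let $w^*$ be as in Lemma \ref{lem:compare}, with this $f$. Then
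\[
w^*-w^g=\partial P^\dg_m\bigl(b^*(w^*-w^g)+(b^*-b^g)w^g\bigr).
\]
Since $[b^*-b^g]\le C\theta$, Corollary \ref{cor:inv} gives $\tn{w^*-w^g}\le r^C\theta W$. Inserting this into the right side and using \eqref{eq:S1} gains a factor $m^{-1/4}$ in the norm $\|\cdot\|_\infty$. Together with Lemma \ref{lem:compare}, we get
\begin{equation}\label{eq:E}
\mathcal E\le r^C\bigl(mK^{-c}+m^{-1/4}\theta\bigr)(1+W)\le r^Cm^{-1/4}\theta\,(1+W).
\end{equation}

\emph{Step 2: Long times.} Here we use the polymer. Suppose that $\psi(0)=0$ and $\partial_t\psi=\cL^\dg\psi+b^g\partial\psi+f'$. By Lemma \ref{lem:good}(2), $\|\psi\|_\infty\le Cr\|f'\|_2$. Writing $\psi=P^\dg_{m_0}(f'+m_0\psi+b^g\partial\psi)$ and applying Corollary \ref{cor:inv}, we obtain
\begin{equation}\label{eq:long}
\tn{\partial\psi}\le r^C\|f'\|_2.
\end{equation}

We cannot take $f'=f_0+me$, because only the slope of $e$ is known to be small. Instead, define $\psi_1$ and $\psi_2$ by
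\[
\psi_1=P^\dg_0(m\Pi e),\qquad\psi_2=P^\dg_{m_0}(b^g\partial\psi_1+b^g\partial\psi_2).
\]
Then $\tn{\partial\psi_1}\lesssim m\mathcal E$. By Corollary \ref{cor:inv} and \eqref{eq:S3}, $\tn{\partial\psi_2}+\|\psi_2\|_\infty\le r^Cm\mathcal E$. The function $\psi=\delta^g-\psi_1-\psi_2$ solves the equation above with $f'=f_0+m\Pi^\perp e+m_0\psi_2$. Since $\|\Pi^\perp e\|_\infty\le W/K$, the bound \eqref{eq:long} gives
\[
\tn{w^g}\le r^C(1+m\mathcal E+mW/K).
\]
For $w$, write
\[
w=\partial P_{m_0}(f_0+m_0\Pi^\perp\delta+bw)+m_0P_{m_0}\Pi w.
\]
Corollary \ref{cor:inv} gives $\tn w\le r^C(1+W/K+\|\Pi w\|_\infty)$, and $\|\Pi w\|_\infty\le\tn{w^g}+\mathcal E$. Combining these bounds with \eqref{eq:E},
\[
W\le r^C+mr^C(\theta+K^{-1})(1+W).
\]
The coefficient of $1+W$ is $o(1)$. Therefore
\begin{equation}\label{eq:final}
W+\|\delta\|_\infty\le r^C,\qquad\|e\|_\infty\le mr^C,\qquad\mathcal E\le r^Cm^{-1/4}\theta.
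\end{equation}

\emph{Step 3: The observables.} We bound the derivative of each observable before normalization.

For (O1), the derivative of $u-X$ is $\partial P_0(bw)$, which is at most $r^C$ by \eqref{eq:S3}. The derivative of $\partial g-X^\dg$ is $\partial P_0^\dg(b^gw^g)+mP^\dg_0\partial e$. Its first term is bounded in the same way. Its second term is $O(m\mathcal E+mWK^{-3/2})$, as one sees by splitting the frequencies at $K$.

For (O2), Bernstein's inequality gives $|\Delta_q\partial e|\le Cq^{1/2}\mathcal E\le r^Cm^{-1/4}\theta q^{1/2}$.

For (O3), a real function $y$ with mean zero satisfies $\sup|y|^2\le2\|y\|\|\partial y\|$. Applying this to $\Pi(e-\bar e)$,
\[
|e-\bar e|\le C(\|e\|_\infty\mathcal E)^{1/2}+CK^{-1/2}W\le m^C\theta^{1/2}.
\]

For (O4), Bernstein's inequality gives the bound $C\rho^{1/2}W\le r^C\lambda^{-1/8}$.

For (O5), equation \eqref{eq:delta} and \eqref{eq:form} give $\|(\partial_t-\lambda A\partial)\Pi_{2K}w\|_2\le K^C$. So the derivative is at most $K^C\tau^{1/2}=K^C\lambda^{-1/4}$.

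After normalization, each of these bounds is smaller than $1/r$. Finally, $|\bar\delta|\le\ell^{-1/2}\|\delta\|_\infty$, which gives the claim about $\bar h$.
\end{proof}

\section{Concentration of the renormalization term}\label{sec:conc}

\begin{thm}\label{thm:conc}
W.o.p., $\cN_T\le1/4$. Consequently, w.o.p.,
\[
\|u/\lambda\|_{\sup}\le\lambda^{-1/3},\qquad\bigl\|(h-\bar h)-(\hp-\overline{\hp})\bigr\|_{\sup}\le\theta^{1/4}.
\]
Moreover, there is a deterministic function $A_\lambda$ such that w.o.p.\ $\sup_{t\le T}|\bar h(t)-A_\lambda(t)|\le\lambda^{-1/2}$.
\end{thm}

\begin{proof}
Put $\chi_0=(1-\lambda^{C_1}\operatorname{dist}(\xi,\Omega_0))_+$. This function is Lipschitz in Cameron--Martin directions, with constant $\lambda^{C_1}$. Its gradient vanishes almost everywhere on $\Omega_0$. By \eqref{eq:nbhd}, it vanishes outside $\Omega_1$.

Fix $t$, and let $f$ be an observable up to time $t$. Define
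\[
\tilde f=f\,\chi_0\,(1-\cN_t)_+ .
\]
On the set where $\chi_0>0$ and $\cN_t<1$, which is open along every Cameron--Martin line, the noise is good up to time $t$. There Theorem \ref{thm:grad} bounds the gradient of every observable by $1/r$. The same bound then holds for their supremum $\cN_t$. Since also $|f|\le1$ on this set, $\tilde f$ is Lipschitz, and almost surely
\[
|\nabla\tilde f|\le2/r+\lambda^{C_1}1_{\Omega_0^c}.
\]

The functions $\chi_0$ and $\cN_t$ and the law of the noise are invariant under spatial translations, and $f$ has spatial average zero. Hence $\E\tilde f=0$. Since $\Omega_0$ holds w.o.p., \eqref{eq:poincare} gives $\E|\tilde f|^p\le C_pr^{-p}$ for every $p$. Thus $|\tilde f|\le r^{-1/2}$ w.o.p. Taking a net of observables, we conclude that w.o.p.
\[
\cN_t(1-\cN_t)_+\le2r^{-1/2}.
\]
In particular, w.o.p.\ $\cN_t\notin[1/4,3/4]$.

This holds simultaneously for all $t$ in a net of polynomial size. If the net is fine enough, then w.o.p.\ $\cN$ increases by less than $1/2$ between consecutive points. As $\cN_0=0$, it follows that $\cN_T\le1/4$. The two displayed bounds follow from Lemma \ref{lem:good}.

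For the last claim, put $\chi_1=\chi_0\min(1,2(1-\cN_T)_+)$ and $A_\lambda(t)=\E[\chi_1\bar h(t)]$. The gradient of $\chi_1$ is polynomially bounded. W.o.p., $\chi_1=1$ and its gradient is zero. Also, $\bar h(t)$ has polynomial moments. By \eqref{eq:poincare} and Theorem \ref{thm:grad}, every $L^p$ norm of $\chi_1\bar h(t)-A_\lambda(t)$ is $O(r^C\ell^{-1/2})$. Since $\ell\ge\lambda^{3/2}$, a net in $t$ finishes the proof.
\end{proof}

\section{Completing the proof of Theorem \ref{thm:main}}\label{sec:end}
By Theorem \ref{thm:conc}, w.o.p.\ the modification of $\Phi$ is not seen on $[0,T]$. So the solution of \eqref{eq:model} exists up to time $\epsilon^{-4}T$ and agrees with the field we have studied. By the same theorem, it suffices to prove the convergence of
\[
\hp_i(t,x-v_it)-\overline{\hp_i}(t),\qquad i=1,\dots,n.
\]
The first term solves \eqref{eq:poly} without the transport term, driven by the noise $\tilde\eta_i(t,x)=\eta_i(t,x-v_it)$.

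Let $\varphi$ and $\psi$ be smooth test functions with compact support in $[0,T]\times\R$. The covariance of $\tilde\eta_i(\varphi)$ and $\tilde\eta_j(\psi)$ is
\[
(\sigma\sigma^{\mathsf T})_{ij}\int_0^T\!\!\int_\T\varphi(t,x+v_it)\,\psi(t,x+v_jt)\,dx\,dt+o(1).
\]
For $i=j$, this tends to $B_i\langle\varphi,\psi\rangle$. For $i\ne j$, we have $|v_i-v_j|\asymp\lambda=o(\ell)$. The supports then overlap only for $t=O(1/\lambda)$, so the covariance tends to zero. Thus the Gaussian fields $\tilde\eta_i$ converge jointly to the independent white noises $\sqrt{B_i}\xi^i$.

When $G_i\ne0$, expand the solution of \eqref{eq:Z} in Wiener chaos, in the moving frame. The tails of the series are small in $L^2$, uniformly in $\lambda$. Each kernel is a product of periodic heat kernels, and converges in $L^2$ to the corresponding kernel on the line. It can therefore be approximated, uniformly for large $\lambda$, by sums of products of test functions with disjoint time supports. Hence the joint convergence of the noises implies joint convergence of the finite-dimensional distributions. When $G_i=0$, the same argument applies to $\hp_i$ itself, which lies in the first chaos.

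The bounds \eqref{eq:Zmom} and \eqref{eq:Zneg} give tightness and uniform integrability of $\log Z$. It follows that the fields $\hp_i(t,x-v_it)-\E\hp_i(t,0)$ converge jointly in law to the independent fields $H_i(t,x)-\E H_i(t,0)$.

It remains to replace the expectation by the spatial average. Since $\hp_i$ is stationary in space, $\E\overline{\hp_i}(t)=\E\hp_i(t,0)$. Moreover,
\[
|\nabla\overline{\hp_i}(t)|^2\le C\ell^{-2}\int_0^t\|\Pi_\lambda Q_{t,s}^*1\|^2\,ds.
\]
On $\Omega_0$ this is $O(r^2/\ell)$, by Lemma \ref{lem:poly}. It is always $O(\lambda)$, because $Q_{t,s}^*1$ is nonnegative with integral $\ell$. By \eqref{eq:poincare}, the variance of $\overline{\hp_i}(t)$ tends to zero. The bounds \eqref{eq:Zmom} and \eqref{eq:Zneg}, or their Gaussian analogues when $G_i=0$, show that the centered averages are tight in $C[0,T]$. So they tend to zero uniformly in $t$, in probability.

This proves the convergence in Theorem \ref{thm:main}. The statement about deterministic centering is the last claim of Theorem \ref{thm:conc}. \qed

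\begin{thebibliography}{99}
\bibitem{AC} A. Adhikari and S. Chatterjee. An invariance principle for the 1D KPZ equation. \emph{Ann. Probab.} 52 (2024).
\bibitem{ABGS} R. Ahmed, C. Bernardin, P. Gon\c calves and M. Simon. A microscopic derivation of coupled SPDE's with a KPZ flavor. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).
\bibitem{AKQ} T. Alberts, K. Khanin and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014).
\bibitem{AOT} A. Azouani, E. Olson and E. S. Titi. Continuous data assimilation using general interpolant observables. \emph{J. Nonlinear Sci.} 24 (2014).
\bibitem{vB} H. van Beijeren. Exact results for anomalous transport in one-dimensional Hamiltonian systems. \emph{Phys. Rev. Lett.} 108 (2012).
\bibitem{BFS} C. Bernardin, T. Funaki and S. Sethuraman. Derivation of coupled KPZ-Burgers equation from multi-species zero-range processes. \emph{Ann. Appl. Probab.} 31 (2021).
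\bibitem{BC} L. Bertini and N. Cancrini. The stochastic heat equation: Feynman--Kac formula and intermittence. \emph{J. Stat. Phys.} 78 (1995).
\bibitem{BG} L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{CGMO} G. Cannizzaro, P. Gon\c calves, R. Misturini and A. Occelli. From ABC to KPZ. \emph{Probab. Theory Related Fields} 191 (2025).
\bibitem{CL} I.-L. Chern and T.-P. Liu. Convergence to diffusion waves of solutions for viscous conservation laws. \emph{Comm. Math. Phys.} 110 (1987).
\bibitem{FSS} P. L. Ferrari, T. Sasamoto and H. Spohn. Coupled Kardar--Parisi--Zhang equations in one dimension. \emph{J. Stat. Phys.} 153 (2013).
\bibitem{FH} T. Funaki and M. Hoshino. A coupled KPZ equation, its two types of approximations and existence of global solutions. \emph{J. Funct. Anal.} 273 (2017).
\bibitem{GH} P. Gon\c calves and K. Hayashi. Derivation of anomalous behavior from interacting oscillators in the high-temperature regime. \emph{Comm. Math. Phys.} 403 (2023).
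\bibitem{GJ} P. Gon\c calves and M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{GIP} M. Gubinelli, P. Imkeller and N. Perkowski. Paracontrolled distributions and singular PDEs. \emph{Forum Math. Pi} 3 (2015).
\bibitem{HQ} M. Hairer and J. Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6 (2018).
\bibitem{HX} M. Hairer and W. Xu. Large scale limit of interface fluctuation models. \emph{Ann. Probab.} 47 (2019).
\bibitem{HO} K. Hayashi and S. Olla. Preprint on the equilibrium fluctuations of weakly anharmonic chains (2025).
\bibitem{KM} A. Kupiainen and M. Marcozzi. Renormalization of generalized KPZ equation. \emph{J. Stat. Phys.} 166 (2017).
\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. \emph{Invent. Math.} 237 (2024).
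\bibitem{LLWZ} D.-Z. Liu, F. Luo, T. Wu and Y. Zong. Subcritical limits of a 1D KPZ growth surface with finite moments. arXiv:2609.08308.
\bibitem{MR} A. Majda and R. Rosales. Resonantly interacting weakly nonlinear hyperbolic waves I. \emph{Stud. Appl. Math.} 71 (1984).
\bibitem{MF} G. R. Moreno Flores. On the (strict) positivity of solutions of the stochastic heat equation. \emph{Ann. Probab.} 42 (2014).
\bibitem{Pisier} G. Pisier. Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Math.} 1206, Springer (1986).
\bibitem{PSSS} V. Popkov, A. Schadschneider, J. Schmidt and G. M. Sch\"utz. Fibonacci family of dynamical universality classes. \emph{Proc. Natl. Acad. Sci. USA} 112 (2015).
\bibitem{Spohn} H. Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. \emph{J. Stat. Phys.} 154 (2014).
\bibitem{TJ} N. Tomczak-Jaegermann. The moduli of smoothness and convexity and the Rademacher averages of the trace classes $S_p$. \emph{Studia Math.} 50 (1974).
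\bibitem{Walsh} J. B. Walsh. An introduction to stochastic partial differential equations. \emph{Lecture Notes in Math.} 1180, Springer (1986).
\bibitem{Yang} K. Yang. Half-space KPZ equation from a class of nonlinear SPDEs. arXiv:2609.40352.
\end{thebibliography}

\end{document}
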